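\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[equation]{Assumption}
\newtheorem{notation}[equation]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
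\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The Brauer--Manin obstruction for zero-cycles on products of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming that Shafarevich--Tate groups are finite, we prove the local-global conjecture for zero-cycles of Colliot-Th\'el\`ene, Sansuc, Kato and Saito for a large class of products of curves, of any genus and over any number field. We ask that each curve have a zero-cycle of degree $1$, and that the Jacobians be pairwise non-isogenous, have endomorphism ring $\Z$, and satisfy a parity condition. Nothing is assumed about their mod $p$ Galois images or about the transcendental Brauer group, and the prime $2$ is included. The global cycles come from points on rank $1$ dihedral twists of the Jacobians, whose local positions we prescribe by varying higher Cassels--Tate pairings.
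\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The purpose of this article is to establish the local-global conjecture for zero-cycles on many products of curves. Let $X$ be a smooth, projective, geometrically integral variety over a number field $K$. Write $\CH_{0,\mathbf A}(X)$ for the product of the groups $\CH_0(X_{K_v})$ over all places $v$, with the archimedean factors taken modulo norms from $\mathbb C$. For an abelian group $M$ put $\widehat M=\varprojlim M/nM$. The Brauer--Manin pairing gives a complex
\begin{equation}\label{eq:E}
\widehat{\CH_0(X)}\longrightarrow\widehat{\CH_{0,\mathbf A}(X)}\longrightarrow\Hom(\Br X,\Q/\Z).
\end{equation}
\emph{Conjecture} (E) asserts that it is exact. The conjecture goes back to Colliot-Th\'el\`ene--Sansuc \cite{CTS81}, Kato--Saito \cite{KS86} and Colliot-Th\'el\`ene \cite{CT95}; we use the formulation in \cite{Wit12}.

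For a curve whose Jacobian has finite Shafarevich--Tate group, (E) is a theorem of Saito \cite{Sai89} and Colliot-Th\'el\`ene \cite{CT99}; see \cite[Remarques 1.1]{Wit12}. A line of work running from Salberger \cite{Sal88} to Harpaz--Wittenberg \cite{HW16,HW20} proves it for many fibrations with rationally connected fibres, and for homogeneous spaces of linear groups. These varieties carry no holomorphic $2$-form.

Much less is known once there are $2$-forms. For K3 surfaces and Kummer varieties there are reductions to conjectures about rational points \cite{Ier21,BN21}. Colliot-Th\'el\`ene, Scavia and Skorobogatov \cite{CTSS26} obtain, from finiteness of Shafarevich--Tate groups, the Hasse principle for zero-cycles of degree $1$ on general surfaces $y^2=f_1(x_1)f_2(x_2)$. For a product of curves the difficulty lies in the Albanese kernel. Gazaki--Hiranouchi \cite{GH21} show that the local Albanese kernels are often $p$-divisible. When they are not, global cycles have to be constructed. Gazaki \cite{Gaz22} and Wills \cite{Wil25} do this, one prime at a time, for certain squares of CM elliptic curves.

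We give a construction of global cycles which works at all primes and in every genus. Here is a special case of the result.

\begin{theorem}\label{thm:node}
Let $C_1,\dots,C_r$ be smooth projective curves of positive genus over a number field $K$, each having a $K$-point, whose Jacobians are simple and pairwise non-isogenous over $K$. Suppose that for each $i$ there is an odd prime at which the special fibre of the minimal regular model of $C_i$ is geometrically integral, with one node as its only singularity. Assume that the Jacobians have finite Shafarevich--Tate groups over all finite extensions of $K$. Then $C_1\times\dots\times C_r$ satisfies Conjecture \textup{(E)}.
\end{theorem}

A proof that Shafarevich--Tate groups of abelian varieties over number fields are finite has recently been announced by OpenAI; see the account in \cite[Section 1]{Geh26}. Granting it, all our results are unconditional. We have not examined that proof, and keep finiteness as a hypothesis.

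\subsection{Statement of the main result}
Let $C_1,\dots,C_r$ be smooth, projective, geometrically integral curves of positive genus over $K$, each having a zero-cycle of degree $1$. Let $J_1,\dots,J_r$ be their Jacobians.

\begin{assumption}\label{ass:main}
We impose two conditions on the Jacobians:
\begin{itemize}
\item[(A)] $\End_K(J_i)=\Z$ for all $i$, and $\Hom_K(J_i,J_j)=0$ for $i\ne j$;
\item[(B)] each $J_i$ has odd $2^\infty$-Selmer rank over some quadratic extension of some finite extension of $K$, the fields being allowed to depend on $i$.
\end{itemize}
\end{assumption}

\begin{theorem}\label{thm:main}
Suppose that Assumption \ref{ass:main} holds, and that each $J_i$ has finite Shafarevich--Tate group over every finite extension of $K$. Then \eqref{eq:E} is exact for $X=C_1\times\dots\times C_r$.
\end{theorem}

Condition (B) can be checked at a single place. In Section \ref{sec:examples} we deduce Theorem \ref{thm:node} and the following.

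\begin{cor}\label{cor:elliptic}
Under the same finiteness hypothesis, $X$ satisfies Conjecture \textup{(E)} if either
\begin{itemize}
\item[(i)] $K$ has a real place, every $C_i$ has odd genus, and \textup{(A)} holds; or
\item[(ii)] the $C_i$ are pairwise non-isogenous elliptic curves with non-integral $j$-invariants.
\end{itemize}
\end{cor}

\begin{remark}
Condition (A) concerns only homomorphisms over $K$, so the curves may be twists of one another. The modules $J_i[p]$ may be reducible, or isomorphic for different $i$, and the transcendental Brauer group of $X$ may well obstruct. On the other hand, every point we construct is forced by parity, which supplies one point on each twist. For this reason we prove nothing about $C\times C$, or about Jacobians failing (B).
\end{remark}

\subsection{Outline of the argument}
The essential case is that of two curves, with Jacobians $A$ and $B$. The Albanese kernel is generated by symbols $\{P,Q\}$, where $P$ and $Q$ are points of $A$ and $B$ over a finite extension. We must approximate, modulo $p^n$, local symbols which are orthogonal to the Brauer group. There are three steps.
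\begin{itemize}
\item[(1)] We realise the local symbols by a pair of Selmer classes modulo $p^N$, with $N$ as large as we wish, over an auxiliary number field (Section \ref{sec:classes}). We have no control over the Selmer groups of this field.
\item[(2)] We twist by characters of order $p$ so that both Selmer groups have corank $1$, with divisible parts approximating the two given classes (Sections \ref{sec:variation} and \ref{sec:points}).
\item[(3)] Finiteness of Shafarevich--Tate groups turns the divisible classes into points, and their symbol is the required cycle.
\end{itemize}

Producing points from Selmer groups of corank $1$ is the method of Swinnerton-Dyer \cite{SD95,HS16}. Twisting at primes where the local cohomology vanishes is due to Mazur--Rubin \cite{MR10}, who also developed parity arguments in dihedral extensions \cite{MR07}. The Cassels--Tate pairing on the $2$-Selmer group was varied by Smith \cite{Smi16} and Harpaz \cite{Har19} when the $2$-torsion is rational. Morgan \cite{Mor23} did so for irreducible $2$-torsion while keeping the Selmer group fixed. Our Proposition \ref{prop:nonvanishing} adapts his formula \cite[Proposition 3.3]{Mor23} for the change in the pairing, and his use of the central extension cut out by a cochain trivialising a cup product. The ideas of controlling higher pairings through differences over cubes of twists, and of changing the lattice in the reducible case, are Smith's \cite{Smi22,Smi25}.

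\subsection{Approximating Selmer classes under twist}
We now state the result behind step (2). Fix a prime $p$ and a prime $\ell\equiv-1\pmod{8p}$. Let $R=\Z_p[\zeta_\ell]$ and $\cO=R[\zeta]$, where $\zeta_\ell,\zeta\in\overline\Q_p$ are roots of unity of orders $\ell$ and $p$.

\begin{assumption}\label{ass:twist}
Let $A$ and $B$ be principally polarised abelian varieties over a number field $L$, with $p$-adic Tate modules $T_A$ and $T_B$. Let $F/L$ be a quadratic extension, and let $\psi\colon G_F\to R^\times$ be a character of order $\ell$ cutting out a dihedral extension of $L$. Let $c\ge0$ be an integer. Assume that:
\begin{itemize}
\item[(a)] some $\sigma\in G_F$ acts trivially on $T_A\oplus T_B$ and has $\psi(\sigma)=\zeta_\ell$;
\item[(b)] the image of $\Z_p[G_F]$ in $\End(T_A)\times\End(T_B)$ contains $p^c$ times that ring;
\item[(c)] $H^1_f(F,T_A(\psi))$ and $H^1_f(F,T_B(\psi))$ have odd rank over $R$.
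\end{itemize}
\end{assumption}

\begin{theorem}[see Proposition \ref{prop:forcing}]\label{thm:twist}
Under Assumption \ref{ass:twist}, let $n\ge1$ and $N=2n+4c+5$. Let $a$ and $b$ be Selmer classes for $T_A(\psi)/p^N$ and $T_B(\psi)/p^N$, and let $S$ be a finite set of places of $F$. Then there is a character $\chi$ of $G_F$ of order $p$, trivial at the places of $S$, such that $H^1_f(F,T_A(\psi\chi))$ and $H^1_f(F,T_B(\psi\chi))$ contain classes congruent to $a$ and $b$ modulo $p^n$ at every place of $S$.
\end{theorem}

It is essential for step (1) that $N$ depends only on $n$ and $c$, and not on $F$.

\subsection{Notation and conventions}
We write $G_k$ for the absolute Galois group of a field $k$, and $\res_v$ and $\inv_v$ for restriction and the invariant map at a place $v$. We often abbreviate $\res_v(a)$ to $a_v$. The Cartier dual of a finite module $M$ is $M^*$, and $\partial$ denotes a Kummer map. Averages over finite sets are denoted by $\mathbb E$.

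Put $\pi=\zeta-1$ and $\F=R/p=\cO/\pi$. By quadratic reciprocity $p$ is a square modulo $\ell$, whereas $-1$ is not. Hence $\zeta_\ell$ and $\zeta_\ell^{-1}$ are not conjugate over $\F_p$.

\section{Setup and preliminary results}

\subsection{Symbols}\label{ssec:symbols}
Fix a zero-cycle $o_i$ of degree $1$ on each $C_i$. For an extension $k/K$, let $e_i$ be the endomorphism of $\CH_0(X_k)$ which projects away the $i$-th factor and then takes the product with $o_i$. The $e_i$ are commuting idempotents, so
\[\CH_0(X_k)=\bigoplus_{I\subseteq\{1,\dots,r\}}Z_I(k),\qquad Z_I(k)=\prod_{i\in I}(1-e_i)\prod_{i\notin I}e_i\cdot\CH_0(X_k).\]
Each $e_i$ is built from push-forwards and finite extensions of scalars, so it preserves the adelic classes orthogonal to $\Br X$. We may regard $Z_I(k)$ as a group of cycles on $\prod_{i\in I}C_i$.

For $I\neq\emptyset$, this group is generated by the \emph{symbols} $\{x_i\}_{k'/k}$. Here $k'/k$ is finite, $x_i\in J_i(k')$ for $i\in I$, and the symbol is the push-forward of the external product of the divisor classes $x_i$. Symbols are multilinear and satisfy the projection formula. The image of a global symbol at $v$ is the sum of the corresponding symbols at the places of $k'$ above $v$.

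\begin{lemma}\label{lem:divisible}
Let $|I|\ge2$, and let $v\nmid p\infty$ be a place of good reduction for all $J_i$ with $i\in I$. Then $Z_I(K_v)$ is $p$-divisible.
\end{lemma}

\begin{proof}
The first entry of a symbol becomes divisible by $p$ over an unramified extension of $k'$. The second entry is a trace from that extension, by \cite[Section 4]{Maz72}. Now use the projection formula.
\end{proof}

\subsection{Brauer classes}\label{ssec:brauer}
Write $A=J_1$, $B=J_2$ and $Z=Z_{\{1,2\}}$, and suppose that (A) holds. By Faltings \cite{Fal83} there is $c\ge0$ such that the image of $\Z_p[G_K]$ contains $p^c(\End T_A\times\End T_B)$. It follows that
\[\mathcal B=\Hom_{G_K}(T_A\otimes T_B,\mu_{p^\infty})\]
is killed by $p^c$. Let $t_i\in H^1(C_i,J_i[p^c])$ be the pull-back of multiplication by $p^c$ along $x\mapsto x-o_i$. Each $\phi\in\mathcal B$ gives a class $\phi(t_1\cup t_2)$ in $\Br(C_1\times C_2)$. Its pairing with a local symbol is
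\begin{equation}\label{eq:brauer}
\big\langle\{x,y\}_{k'/K_v},\phi\big\rangle=\inv_{k'}\phi(\partial x\cup\partial y).
\end{equation}

\subsection{Selmer conditions}\label{ssec:selmer}
Let $A$ be an abelian variety over a number field $F$. Let $T=T_A\otimes\Pi$, where $\Pi$ is a $\Z_p$-lattice on which $G_F$ acts through a finite quotient. Let $H^1_f(F_w,T)$ be the Bloch--Kato subgroup for $w\mid p$, and all of $H^1(F_w,T)$ otherwise. These conditions define $H^1_f(F,T)$, and their images modulo $p^i$ define $\Sel(F,T/p^i)$. We use the following standard facts \cite{BK90,Mil06}.

The conditions for $T/p^i$ and its Cartier dual are exact annihilators. They are compatible with pull-back along the inclusions $T/p^i\to T/p^j$, and they are the unramified conditions at places $w\nmid p\infty$ where $T$ is unramified. If $G_{F_w}$ acts trivially on $\Pi$, the condition at $w$ is the image of the injective Kummer map on $A(F_w)\otimes\Pi/p^i$. If $H^0(F,T/p)=0$, then $\Sel(F,T/p^i)$ is the $p^i$-torsion in $\varinjlim_j\Sel(F,T/p^j)$, and $H^1_f(F,T)$ is the Tate module of this limit. If $\Pi=\Z_p[\Gal(F'/F)]$ and $A$ has finite Shafarevich--Tate group over $F'$, then $H^1_f(F,T)=A(F')\otimes\Z_p$.

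We will often use the following consequence of Poitou--Tate duality \cite[Theorem I.4.10]{Mil06}.

\begin{lemma}\label{lem:PT}
Let $S$ be a finite set of places of $F$ containing those dividing $p\infty$, and let $Q$ be any set of primes disjoint from $S$. Let $M$ be a finite $G_F$-module of $p$-power order, unramified outside $S\cup Q$. A family $(a_w)_{w\in S}$ of local classes comes from a global class unramified outside $S\cup Q$ if and only if it is orthogonal to every class in $H^1(F,M^*)$ which is unramified outside $S\cup Q$ and trivial at all primes of $Q$.
\end{lemma}

\subsection{Parity of ranks}
Let $A$ be principally polarised over a number field $L$, and let $F/L$ be quadratic. Morgan \cite[Theorem 10.20]{Mor19} proves that the $2^\infty$-Selmer rank satisfies
\begin{equation}\label{eq:parity}
(-1)^{\rk_2(A/F)}=\prod_{v\text{ non-split in }F/L}\Omega(A,F_v/L_v).
\end{equation}
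Here the sign $\Omega(A,F_v/L_v)$ depends only on the polarised variety over $L_v$ and on $F_v$. We take it to be $1$ at places $v\nmid2\infty$ of good reduction. Any local quadratic extension can be globalised so that finitely many other given places split. Hence (B) holds for $J_i$ if and only if $\Omega(J_i,k''/k')=-1$ for some quadratic extension $k''$ of some finite extension $k'$ of a completion of $K$.

\begin{lemma}\label{lem:dihedral}
Let $\psi$ be a character of $G_F$ of order $\ell$, trivial at the primes of bad reduction of $A$, and cutting out a dihedral extension $F_\psi/L$. If $A$ has finite Shafarevich--Tate group over $F_\psi$, then $\rk_RH^1_f(F,T_A(\psi))\equiv\rk A(F)\pmod2$.
\end{lemma}

\begin{proof}
The left side is the common multiplicity in $A(F_\psi)\otimes\mathbb C$ of the $2$-dimensional irreducible representations of $\Gal(F_\psi/L)$. By \cite[Proposition 4.17]{DD10}, its sum with $\rk A(F)$ is congruent modulo $2$ to $\operatorname{ord}_\ell\big(C(A/F_\psi)/C(A/F)\big)$. Here $C=\prod_{w\nmid\infty}c_w|\omega/\omega_w^\circ|_w$ is formed from the Tamagawa numbers, a fixed exterior form $\omega$, and the N\'eron forms $\omega_w^\circ$. The bad primes split completely in $F_\psi/F$, so the quotient is $C(A/F)^{\ell-1}$, a square.
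\end{proof}

\section{Selmer classes with specified local behaviour}\label{sec:classes}

Let $k$ be a number field, and let $M$ and $M'$ be finite $G_k$-modules killed by $p^N$. Let $E/k$ be a finite Galois extension splitting $M$, $M'$ and $\mu_{p^N}$. Assume that $\Gal(E/k)$ has a normal subgroup of order prime to $p$ which fixes $\mu_{p^N}$ and fixes no non-zero element of $M\oplus M'$. Then
\begin{equation}\label{eq:noinflation}
H^1(E/k,M^*)=H^1(E/k,M'^*)=0.
\end{equation}
Let $S$ be a finite set of places containing those dividing $p\infty$ and those ramified in $E$.

\begin{proposition}\label{prop:classes}
For $v\in S$ let $a_v\in H^1(k_v,M)$ and $b_v\in H^1(k_v,M')$. Suppose that
\[\sum_{v\in S}\inv_v\phi(a_v\cup b_v)=0\quad\text{for every equivariant }\phi\colon M\otimes M'\to\mu_{p^N}.\]
Let $S_0\subseteq S$ consist of places with $a_v=b_v=0$, and let $E_\infty/k$ be a Galois extension unramified outside $S$. Then there is an extension $L/k$ of odd degree, linearly disjoint from $E_\infty$ and totally split at $S_0$, and a class in $H^1(L,M\oplus M')$ with the following properties.
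\begin{itemize}
\item[(i)] It is unramified outside $S$.
\item[(ii)] Above each $v\in S$ there is one place $w$ with $L_w=k_v$ at which it equals $(a_v,b_v)$. At every other place above $v$ it is the restriction of $(a_v,0)$, $(0,b_v)$ or $(0,0)$.
\end{itemize}
\end{proposition}

We first construct classes over $k$, allowing extra ramification. We then remove this ramification by moving a divisor on a curve, in the manner of \cite{Sal88}.

\subsection{Classes with auxiliary ramification}

\begin{lemma}\label{lem:auxiliary}
There are $a\in H^1(k,M)$ and $b\in H^1(k,M')$, with the given restrictions at $S$, such that at any prime outside $S$ where one of them is ramified, the other is trivial.
\end{lemma}

\begin{proof}
By Chebotarev's theorem and \eqref{eq:noinflation}, a class in $H^1(k,M^*)$ is zero if it is trivial at almost all primes split in $E$. By Lemma \ref{lem:PT} we may therefore prescribe $a$ at any finite set of places. Besides the $a_v$, prescribe unramified classes at some primes split in $E$, whose values on Frobenius generate $M$. Then $a$ restricts to a surjection $G_E\to M$. Let $E'$ be the fixed field of its kernel, and let $Q_a$ be the set of primes outside $S$ where $a$ ramifies.

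Put $b_v=0$ for $v\in Q_a$. Apply Lemma \ref{lem:PT} to the finite set $S\cup Q_a$, taking for $Q$ the remaining primes split in $E'$. A class in $H^1(k,M'^*)$ which is trivial at $Q$ vanishes on $G_{E'}$. Its restriction to $G_E$ is then $f\circ a$ for an equivariant map $f\colon M\to M'^*$, so by \eqref{eq:noinflation} the class is $f_*a$. By hypothesis it is orthogonal to $(b_v)$. Thus $b$ exists, and $a$ is trivial at the primes of $Q$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:classes}}
Take $a$ and $b$ from Lemma \ref{lem:auxiliary}, and let $Q_a$ and $Q_b$ be the sets of primes outside $S$ where they ramify. If both are empty, take $L=k$. Assume from now on that this is not so.

View $\mathbf M=M\oplus M'$ as a finite group scheme, and let $V$ be the sum of two copies of its regular representation. As in the Godeaux--Serre construction, let $W\subset\mathbb P(V)/\mathbf M$ be the image of the locus where the action is free. Then $W$ is smooth, its complement has codimension at least $2$, and it carries a torsor $t\in H^1(W,\mathbf M)$. The twists of $\mathbb P(V)$ by classes in $H^1(k,\mathbf M)$ are projective spaces. So each such class is $t(y)$ for some $y\in W(k)$, and $y$ can be chosen to approximate finitely many local points having that class. Choose distinct points $y_{10},y_{01},y_{00}\in W(k)$ with classes $(a,0)$, $(0,b)$ and $(0,0)$.

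\medskip\noindent\textbf{Claim.} There is a fourth point $y_{11}\in W(k)$, of class $(a,b)$, and a smooth, projective, geometrically connected curve $Y\subset W$ through all four points, such that $y_{11}-y_{10}\in p^N\Jac_Y(k_v)$ for $v\in Q_a$, and $y_{11}-y_{01}\in p^N\Jac_Y(k_v)$ for $v\in Q_b$.

\medskip\noindent\textbf{Proof of claim.} By Bertini's theorem, $\dim W-1$ general forms $f_i$ of one large degree vanishing at the three points cut out a smooth, projective, geometrically connected curve $Y_0\subset W$. For $v\in Q_a$ choose $y_v\in Y_0(k_v)$ close to, but different from, $y_{10}$. Then $y_v-y_{10}\in p^N\Jac_{Y_0}(k_v)$, and $t(y_v)=\res_v(a,b)$ because $b_v=0$. For $v\in Q_b$ do the same with $y_{01}$.

Fix a form $g$ of the same degree vanishing at the three points and at no $y_v$. Take $y_{11}$ of class $(a,b)$ very close to all the $y_v$, and let $Y$ be cut out by the forms $f_i-(f_i/g)(y_{11})\,g$. These are $v$-adically close to the $f_i$, so $Y$ is again smooth, geometrically connected and contained in $W$. Multiplication by $p^N$ is \'etale on the relative Jacobian of the family of such curves. Divisibility by $p^N$ is therefore an open condition, and persists. \qed

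\medskip
For a large integer $j$, consider the divisor of odd degree
\[\mathfrak d=y_{11}+(jp^N-1)(y_{10}+y_{01})+2j\,y_{00}.\]
By Krasner's lemma, if $y'$ is close enough to a closed point $y$ of $Y_{k_v}$, then $k_v(y')\supseteq k_v(y)$ and $t(y')$ is the restriction of $t(y)$. Let $S_1\supseteq S\cup Q_a\cup Q_b$ be a finite set outside which $t$ extends to a proper model of $Y$. At places outside $S_1$, all values of $t$ are unramified. For $v\in S_1$ we choose a divisor $\mathfrak d_v\in|\mathfrak d|(k_v)$ as follows.

Suppose that $v\in Q_a$. By the claim, $y_{11}+(jp^N-1)y_{10}\sim p^N\mathfrak e$ with $\mathfrak e$ of degree $j$. We can take $\mathfrak e$ effective, reduced and disjoint from the four points. Let $s_0$ be a section of $\mathcal O_Y(\mathfrak d)$ with divisor $p^N\mathfrak e+(jp^N-1)y_{01}+2jy_{00}$. At each point $e$ of $\mathfrak e$ fix a local parameter $z_e$, and a uniformiser $\varpi_e$ of $k_v(e)$. By Riemann--Roch there is a section $s_1$ such that $s_0/s_1$ has leading term $\varpi_ez_e^{p^N}$ at each $e$. Let $\mathfrak d_v$ be the divisor of $s_0-\lambda^{p^N}s_1$, for small $\lambda\in k_v^\times$.

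The points of $\mathfrak d_v$ near $e$ have ramification index divisible by $p^N$ over $k_v(e)$. Since $v\notin S$, the values of $t$ at these points are unramified. The other points of $\mathfrak d_v$ are near $y_{01}$ or $y_{00}$, where $t$ is trivial over $k_v$. For $v\in Q_b$ we proceed symmetrically.

Suppose that $v\in S_0$. We take for $\mathfrak d_v$ a sum of distinct $k_v$-points at which $t$ is trivial. For this it is enough to show, for a neighbourhood $O$ of a point $y\in Y(k_v)$, that every large multiple $iy$ is equivalent to a sum of distinct points of $O$. The classes $\sum(y_\nu-y)$ with $y_\nu\in O$ form a semigroup in the compact group $\Jac_Y(k_v)$, so their closure is a group. The semigroup contains a non-empty open set of values taken at points where the Abel--Jacobi map is submersive, and it meets the negative of that set. After adding copies of $y$, we find for all large $i$ a point of $O^i$ at which the Abel--Jacobi map is zero and submersive. The nearby points of the same fibre have Zariski dense image in $|iy|$, so one of them gives a reduced divisor.

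For the remaining $v\in S_1$, put $\mathfrak d_v=\mathfrak d$.

The universal divisor over $|\mathfrak d|$ is a projective bundle over $Y$, so is geometrically irreducible. By Hermite's theorem, the subextensions of $E_\infty/k$ of degree at most $\deg\mathfrak d$ generate a finite extension $E_1$. Hilbert's irreducibility theorem with weak approximation gives a member of $|\mathfrak d|$ which is close to every $\mathfrak d_v$, and is a closed point $y$ remaining irreducible over $E_1$. The field $L=k(y)$ and the class $t(y)$ have the required properties. \qed

\section{The behaviour of Selmer groups under twist}\label{sec:variation}

In this section and the next, Assumption \ref{ass:twist} is in force. Fix $n\ge1$ and put
\[\rho=n+2,\qquad m=\rho+2c,\qquad N=2m+1.\]
Let $T=T_A(\psi)\oplus T_B(\psi)$ and $T'=T_A(\psi^{-1})\oplus T_B(\psi^{-1})$. The Weil pairings give a perfect pairing $e\colon T\times T'\to R(1)$, and we write $\langle x,y\rangle_w=\inv_we(x\cup y)$.

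Let $S$ be a finite $\Gal(F/L)$-stable set of places of $F$. We require it to contain the places dividing $p\infty$, those where $A$ or $B$ has bad reduction or $\psi$ ramifies, and at least one place which is non-split over $L$. Choose $\tau\in G_L\setminus G_F$ in a decomposition group at such a place.

For a cocycle $x$ put ${}^\tau x(g)=\tau x(\tau^{-1}g\tau)$. This operation interchanges $T$ and $T'$. Choose decomposition groups so that, for each pair of distinct places $w$ and $\tau w$, one is the conjugate of the other by $\tau$. All the characters by which we twist are trivial on $\tau^2$. Hence $x\mapsto{}^\tau x$ is an involution on cohomology, and commutes with restriction to such pairs of places. Since $e$ is alternating and the cup product anticommutes in degree $1$,
\begin{equation}\label{eq:symmetry}
\langle x,{}^\tau x'\rangle_w=\langle x',{}^\tau x\rangle_{\tau w}.
\end{equation}

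\subsection{Auxiliary primes}
Call a finite $G_F$-module \emph{good} if its simple constituents occur in $T/p$ or $T'/p$. Cartier duals of good modules are good, and $\sigma-1$ is invertible on every good module. Let $F_N$ be the field cut out over $F$ by $A[p^N]$, $B[p^N]$ and $\psi$. It contains $\mu_{p^N}$.

Let $\cP$ be the set of primes $w\notin S$ which split in $F(A[p],B[p])$ and have $\psi(\mathrm{Frob}_w)\ne1$. If $D$ is good and $w\in\cP$, then $H^0(F_w,D)=H^0(F_w,D^*)=0$. So all the local cohomology of $D$ at $w$ vanishes, whether or not $D$ is ramified there.

If $D$ is simple and good, then $H^1(F_N/F,D)=0$, because $\sigma$ is central in $\Gal(F_N/F)$. By Chebotarev's theorem we can choose a finite set $\Sigma=\Sigma^+\sqcup\tau\Sigma^+$ of primes outside $S$, totally split in $F_N/L$, with the following property: for each such $D$, every non-zero class in $H^1(F,D)$ unramified outside $S$ is non-zero at some prime of $\Sigma$. Let $G$ be the Galois group of the maximal extension of $F$ unramified outside $S\cup\Sigma\cup\cP$.

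\begin{lemma}\label{lem:good}
Let $D$ be a good $G$-module, killed by $p^N$, on which the decomposition groups at $\Sigma$ act trivially. Then:
\begin{itemize}
\item[(i)] $H^1(G,D)\to\bigoplus_{w\in\Sigma}H^1(F_w,D)$ is injective;
\item[(ii)] $H^1(G,D)\to\bigoplus_{w\in S}H^1(F_w,D)$ is surjective;
\item[(iii)] $H^2(G,D)\to\bigoplus_{w\in S\cup\Sigma}H^2(F_w,D)$ is injective.
\end{itemize}
\end{lemma}

\begin{proof}
For simple $D$, part (i) holds by the choice of $\Sigma$. For $D'\subseteq D$ and $w\in\Sigma$, the map $H^1(F_w,D')\to H^1(F_w,D)$ is injective, since the action is trivial. So (i) follows in general by induction on the length. Parts (ii) and (iii) follow from (i) for $D^*$ by Poitou--Tate duality.
\end{proof}

\begin{notation}
Let $\Delta$ be the maximal elementary abelian $p$-quotient of $G$ in which all places of $S\cup\Sigma$ split completely. It has the involution $\delta^*=\tau^{-1}\delta^{-1}\tau$. Let $\cX=\Hom_{\mathrm{cts}}(\Delta,\F_p)$. For $\eta\in\cX$ put $\eta^*(\delta)=\eta(\delta^*)$ and $\eta^+=\eta+\eta^*$. Write $T_\eta=T_{A,\eta}\oplus T_{B,\eta}$ for the twist of $T\otimes_R\cO$ by the character $\zeta^\eta$.
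\end{notation}

Choose an infinite subset of $\cP$ disjoint from its conjugate under $\tau$. Its primes have norm $1$ modulo $p$. By class field theory, the elements of $\cX$ unramified outside this subset form a space of infinite dimension. Let $\cX^\circ$ be a complement in that space to the everywhere unramified characters. For each non-zero $\eta\in\cX^\circ$, the character $\eta^+$ is ramified at some prime.

\subsection{Selmer groups as intersections of isotropic submodules}\label{ssec:isotropic}
The description in this subsection is of a familiar kind; compare \cite[Section 1.4]{How04} and \cite{BKLPR}. The $R/p^N$-module
\[H=\bigoplus_{w\in\Sigma}H^1(F_w,T/p^N)\]
is free. By \eqref{eq:symmetry}, the perfect pairing $(h,h')=\sum_{w\in\Sigma}\langle h,{}^\tau h'\rangle_w$ is the bilinear form of the quadratic form $q(h)=\sum_{w\in\Sigma^+}\langle h,{}^\tau h\rangle_w$. The unramified classes form a free summand $H_{\mathrm{ur}}$ of half the rank, on which $q$ vanishes.

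For $\eta=\eta^*$ and $i\le N$, let $U_i(\eta)\subseteq H^1(G,T_\eta/p^i)$ consist of the classes satisfying the Selmer conditions at $S$. By Lemma \ref{lem:good}(i) we may view it inside $H\otimes\cO/p^i$. Its intersection with $H_{\mathrm{ur}}\otimes\cO/p^i$ is $\Sel(F,T_\eta/p^i)$.

\begin{lemma}\label{lem:free}
The module $U_N(\eta)$ is a free direct summand of $H\otimes\cO$, equal to its own orthogonal complement. Its reduction modulo $p^i$ is $U_i(\eta)$, and $q$ vanishes on $U_{2m}(\eta)$.
\end{lemma}

\begin{proof}
As $\eta=\eta^*$, conjugation by $\tau$ takes $T_\eta/p^i$ to its Cartier dual. By Poitou--Tate duality, each $U_i(\eta)$ is its own orthogonal complement. In particular the length of $U_N(\eta)$ is $N$ times that of $U_1(\eta)\cong U_N(\eta)[p]$. This forces $U_N(\eta)$ to be free over $\cO/p^N$, and hence a summand. Its reduction is $U_i(\eta)$ by comparison of lengths. Finally, $2q(h)=(h,h)$ and $N=2m+1$.
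\end{proof}

We write $U$ for the analogue of $U_N(0)$ with coefficients in $R$, to which the lemma also applies. All these modules are orthogonal sums of an $A$-part and a $B$-part, and the next lemma applies to each part separately.

\begin{lemma}\label{lem:normal}
Modulo $p^{2m}$ there is a hyperbolic basis $(f_i,f_i')$, with the $f_i$ a basis of $H_{\mathrm{ur}}$, such that $U$ has the basis
\[f_i+\sum_{j\le t}M_{ij}f_j'\quad(i\le t),\qquad f_i'\quad(i>t),\]
where $M$ is an alternating $t\times t$ matrix with entries in the maximal ideal. The Selmer group modulo $p^{2m}$ is then $\ker M$. The same holds for $U_N(\eta)$, over $\cO$.
\end{lemma}

\begin{proof}
If $U$ and $H_{\mathrm{ur}}$ differ modulo the maximal ideal, choose $f\in H_{\mathrm{ur}}$ and $f'\in U$ with $(f,f')=1$. Split off the hyperbolic plane they span, and use induction. Otherwise $U$ is the graph of a map from $H_{\mathrm{ur}}$ to a complement on which $q$ vanishes. The matrix of this map is alternating because $q(U)=0$.
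\end{proof}

The kernel of an alternating matrix is a free module plus two copies of another module. For fixed $\eta=\eta^*$ we can repeat the argument modulo any power of $p$, using a new set $\Sigma$ at which $\eta$ is trivial. We obtain
\begin{equation}\label{eq:structure}
\varinjlim_i\Sel(F,T_{A,\eta}/p^i)\cong(\cO[1/p]/\cO)^{r_\eta}\oplus Y\oplus Y,\qquad Y\text{ finite},
\end{equation}
and likewise for $B$. In Lemma \ref{lem:normal}, $t$ is the minimal number of generators of $\ker M$. So by Assumption \ref{ass:twist}(c), $t$ is odd for both parts of $U$.

\subsection{Lifting cocycles to all twists}
Choose a basis $(u_i)$ of $U$, each element lying in the $A$-part or the $B$-part. Let $T_i$ be the corresponding summand of $T$, and put $\mathbf T=\bigoplus_iT_i/p^N$. Represent $u_i$ by the cocycle $x_i$ with $x_i(\sigma)=0$, and let $x=(x_i)\colon G\to\mathbf T$. Let $\Lambda\subseteq\mathbf T$ be the $R$-span of the values of $x$; it is stable under $G$. Put $y={}^\tau x$ and $\Lambda'=\tau\Lambda$. The cocycle relation gives
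\begin{equation}\label{eq:commutator}
x(\sigma g\sigma^{-1}g^{-1})=(\zeta_\ell-1)x(g)\qquad(g\in G).
\end{equation}

\begin{lemma}\label{lem:index}
The module $\Lambda$ contains $p^c\mathbf T$.
\end{lemma}

\begin{proof}
Let $\mathcal E=(\End T_A\times\End T_B)\otimes R$. By Assumption \ref{ass:twist}(a) and (b), $\Lambda\supseteq p^c\mathcal E\Lambda$. If $\mathcal E\Lambda\ne\mathbf T$, then $\Lambda$ is killed by a non-zero $\mathcal E$-linear map from $\mathbf T$ to $T_A(\psi)/p$ or $T_B(\psi)/p$. Such a map is an $\F$-linear combination of the projections. It would give a relation among the $u_i$ in $H/p$, contrary to Lemma \ref{lem:free}.
\end{proof}

\begin{lemma}\label{lem:lift}
For the finite quotients $\Delta'$ of $\Delta$, there is a compatible system of classes $\tilde x\in H^1(G,\Lambda[\Delta'])$ lifting $x$, such that $\res_w\tilde x=\res_wx\otimes1$ for all $w\in S$. Here $g\in G$ acts on $\Lambda[\Delta']=\Lambda\otimes\Z[\Delta']$ by $g\otimes[g]$.
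\end{lemma}

\begin{proof}
Let $D$ be the kernel of $\Lambda[\Delta']\to\Lambda$. This surjection splits locally at $S\cup\Sigma$, so the obstruction to lifting $x$, which lies in $H^2(G,D)$, vanishes by Lemma \ref{lem:good}(iii). By part (ii) we can correct the lift at $S$. By part (i) there are only finitely many lifts for each $\Delta'$, so a compatible choice exists.
\end{proof}

In each computation below we tacitly replace $\Delta$ by a large enough finite quotient stable under $*$. Put $\tilde y=({}^\tau\tilde x)^*$. This class lifts $y$, and takes values in $\Lambda'[\Delta]$ with the action $g\otimes[g]^{-1}$. For $w\in S$ we have $\res_w\tilde y=\res_wy\otimes[\delta_w]$ for some $\delta_w\in\Delta$.

\begin{notation}
For an element $\Phi=\sum a_\delta[\delta]$ with coefficients in an $R$-module or an $\cO$-module, define its \emph{values} and \emph{moments} by
\[\Phi(\eta)=\sum_\delta a_\delta\zeta^{\eta(\delta)},\qquad\Phi\{\eta_1,\dots,\eta_d\}=\sum_\delta a_\delta\,\eta_1(\delta)\cdots\eta_d(\delta)\bmod\pi.\]
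The $d$-fold difference of $\eta\mapsto\Phi(\eta)$ in the directions $\eta_1,\dots,\eta_d$ is
\begin{equation}\label{eq:difference}
\sum_\delta a_\delta\zeta^{\eta(\delta)}\prod_{i=1}^d\big(\zeta^{\eta_i(\delta)}-1\big)\equiv\pi^d\,\Phi\{\eta_1,\dots,\eta_d\}\pmod{\pi^{d+1}}.
\end{equation}
\end{notation}

Let $u_i(\eta)\in H\otimes\cO$ be the restriction to $\Sigma$ of $\tilde x_i(\eta)$. It is congruent to $u_i$ modulo $\pi$. For $\eta=\eta^*$, the $u_i(\eta)$ therefore form a basis of $U_N(\eta)$. We wish to prescribe the numbers $(u_i(\eta),u_j)$. To obtain an exact symmetry, which is needed when $p=2$, we add a correction term and define
\begin{equation}\label{eq:Xi}
\Xi_{ij}=\sum_{w\in\Sigma}\langle\tilde x_i,y_j\rangle_w+\sum_{w\in\Sigma^+}\langle\tilde x_i-x_i,\tilde y_j-y_j\rangle_w\ \in(R/p^N)[\Delta].
\end{equation}
The local pairings are extended bilinearly over the group ring. The matrix $\Xi$ is block diagonal, with one block for $A$ and one for $B$.

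\begin{lemma}\label{lem:antisymmetric}
We have $\Xi_{ij}(0)=0$ and $\Xi_{ji}^*=-\Xi_{ij}$.
\end{lemma}

\begin{proof}
The terms $\langle x_i,y_j\rangle_w$ and $\langle\tilde x_i,\tilde y_j\rangle_w$ vanish for $w\notin\Sigma$. At $S$ this is because the Selmer conditions are orthogonal. By reciprocity, both sum to zero over $\Sigma$, and this gives the first assertion. By \eqref{eq:symmetry},
\[\Xi_{ji}^*=\sum_{w\in\Sigma}\langle x_i,\tilde y_j\rangle_w+\sum_{w\in\tau\Sigma^+}\langle\tilde x_i-x_i,\tilde y_j-y_j\rangle_w.\]
Adding \eqref{eq:Xi} gives $\sum_{w\in\Sigma}\big(\langle\tilde x_i,\tilde y_j\rangle_w+\langle x_i,y_j\rangle_w\big)=0$.
\end{proof}

\subsection{Non-vanishing of moments}\label{ssec:moments}
Fix a block diagonal alternating matrix $\lambda=(\lambda_{ij})$ over $\cO$ which is not divisible by $p^\rho$. Consider the pairing $(t,t')\mapsto\sum_{i,j}\lambda_{ij}e(t_i,t_j')$ on $\Lambda\times\Lambda'$. By Lemma \ref{lem:index}, its values generate $\pi^s(\cO/p^N)(1)$ for some
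\begin{equation}\label{eq:s}
s<(\rho+2c)(p-1)=m(p-1).
\end{equation}
Dividing by $\pi^s$ gives an equivariant pairing $\beta\colon\Lambda\times\Lambda'\to(\cO/\pi^{-s}p^N)(1)$ which is non-zero modulo $\pi$.

Define $\Phi\in(\cO/\pi^{-s}p^N)[\Delta]$ by the formula \eqref{eq:Xi}, with $\beta$, $\tilde x$ and $\tilde y$ in place of $e$, $\tilde x_i$ and $\tilde y_j$. Then $\pi^s\Phi=\sum_{i,j}\lambda_{ij}\Xi_{ij}$. Multiplication by $\pi^s$ is injective from $\cO/\pi^{-s}p^N$ to $\cO/p^N$. So Lemma \ref{lem:antisymmetric} and its proof give
\begin{equation}\label{eq:Phi}
\Phi^*=\Phi,\qquad\Phi(0)=0,\qquad\inv_w\beta(x\cup y)=0\ \text{ for }w\in S.
\end{equation}

\begin{proposition}\label{prop:nonvanishing}
Let $d\ge2$, and let $\tr\colon\F\to\F_p$ be a non-zero linear form. Let $\chi_1,\dots,\chi_{d-1}\in\cX$ be such that:
\begin{itemize}
\item[(i)] every non-trivial linear combination of the $\chi_i$ is ramified at some prime;
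\item[(ii)] for $w\in\Sigma$, the moments of $\res_w\tilde x$ and $\res_w\tilde y$ vanish on every non-empty subfamily of the $\chi_i$.
\end{itemize}
Then there is $\eta\in\cX$ with $\tr\Phi\{\chi_1,\dots,\chi_{d-1},\eta\}\ne0$.
\end{proposition}

\begin{proof}
Let $\mathcal R=\F_p[\epsilon_1,\dots,\epsilon_{d-1}]/(\epsilon_1^2,\dots,\epsilon_{d-1}^2)$, and let $\kappa=\prod_i(1+\chi_i\epsilon_i)\colon\Delta\to\mathcal R^\times$. Applying $\kappa$ to $\tilde x$ and $\tilde y$ gives cocycles $\sx$ and $\sy$, with values in
\[\mathsf M=(\Lambda/p)\otimes\mathcal R(\kappa)\quad\text{and}\quad\mathsf M'=(\Lambda'/p)\otimes\mathcal R(\kappa^{-1}).\]
Combining $\tr\circ\beta$ with the coefficient of $\epsilon_1\cdots\epsilon_{d-1}$ gives a non-zero equivariant pairing $\mathsf b\colon\mathsf M\times\mathsf M'\to\mu_p$. Cup products in this proof are taken with respect to $\mathsf b$, and $\mu_p$ is written additively.

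\smallskip\emph{Step 1: the cocycles are independent.} Let $G_0$ be the subgroup of $\ker\kappa$ fixing $F_N$. We show that the homomorphism $(\sx,\sy)\colon G_0\to\mathsf M\oplus\mathsf M'$ is surjective. Its image is stable under $G$. By (i), the $\chi_i$ remain independent over $F_N$. So $G$ has elements acting on $\mathsf M\oplus\mathsf M'$ by $(\zeta_\ell,\zeta_\ell^{-1})$, and by $(1+\epsilon_i,1-\epsilon_i)$ for each $i$. As $\zeta_\ell$ and $\zeta_\ell^{-1}$ are not conjugate, the first of these generates the ring $\F\times\F$. The image is therefore a direct sum of $\F\otimes\mathcal R$-submodules of $\mathsf M$ and $\mathsf M'$. These surject onto $\Lambda/p$ and $\Lambda'/p$, by \eqref{eq:commutator} and its conjugate under $\tau$. Nakayama's lemma gives the surjectivity.

\smallskip\emph{Step 2: a trivialising cochain.} The class $\sx\cup\sy$ vanishes at every place. At $S$ this follows from \eqref{eq:Phi}. At $\Sigma$ it holds because, by (ii), the local classes are $x\otimes1$ and $y\otimes1$, and $d\ge2$. At other places the local classes are zero or unramified. Hence $\sx\cup\sy=d\gamma$ for a continuous cochain $\gamma\colon G_F\to\mu_p$.

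For $g,h\in G_F$ with images in $G_0$, the commutator $z=[g,h]$ satisfies
\[\sx(z)=\sy(z)=0,\qquad\gamma(z)=\mathsf b(\sx(h),\sy(g))-\mathsf b(\sx(g),\sy(h)).\]
By Step 1 we can fix such a $z$ with $\gamma(z)\ne0$. Let $F_1\supseteq F_N$ be a finite Galois extension of $F$ through which $\kappa$, $\sx$, $\sy$ and $\gamma$ factor. Let $S_1\supseteq S\cup\Sigma$ be a finite set outside which $F_1$ is unramified. Enlarge $F_1$, without changing $S_1$, so that it kills the finitely many classes in $H^1(F,\mu_p)$ unramified outside $S_1$.

\smallskip\emph{Step 3: a formula for the moment.} Let $\eta\in\cX$ be trivial at all places of $S_1$. Adjoin a further variable $\epsilon$ of square zero, and apply $\kappa\cdot(1+\eta\epsilon)$ to $\tilde x$. The resulting class is represented by $\sx+\epsilon\sx_\eta$, where $\sx_\eta$ is a cochain on $G$ with $d\sx_\eta=-\eta\cup\sx$. Thus
\[\omega=\sx_\eta\cup\sy-\eta\cup\gamma\]
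is a $2$-cocycle. We compute its local invariants.

The moment $\Phi\{\chi_1,\dots,\chi_{d-1},\eta\}$ is the coefficient of $\epsilon_1\cdots\epsilon_{d-1}\epsilon$ in the image of $\Phi$. By (ii), at $w\in\Sigma$ the images of $\tilde x-x$ and $\tilde y-y$ are both multiples of $\epsilon$. So the correction term contributes nothing, and
\[\tr\Phi\{\chi_1,\dots,\chi_{d-1},\eta\}=\sum_{w\in\Sigma}\inv_w\omega,\]
where we identify $\frac1p\Z/\Z$ with $\F_p$.

At $w\in S$ the cochain $\sx_\eta$ is a coboundary, by Lemma \ref{lem:lift}. At the other places of $S_1\setminus\Sigma$, the class $\omega$ is a cup product of classes which are zero or unramified. Outside $S_1\cup\cP$ the cocycle $\omega$ is unramified. All these places contribute zero.

For $w\in\cP\setminus S_1$ there is a unique $\mathsf n_w\in\mathsf M'$ with $\res_w\sy=d\mathsf n_w$. Locally $\omega$ is cohomologous to $-\eta\cup\nu_w$, where
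\[\nu_w=\gamma+\sx\cup\mathsf n_w\]
is an unramified homomorphism $G_{F_w}\to\mu_p$. Reciprocity now gives
\begin{equation}\label{eq:formula}
\tr\Phi\{\chi_1,\dots,\chi_{d-1},\eta\}=\sum_{w\in\cP\setminus S_1}\inv_w(\eta\cup\nu_w).
\end{equation}
Only primes at which $\eta$ ramifies contribute to this sum.

\smallskip\emph{Step 4: choice of $\eta$.} Choose primes $w,w'\notin S_1$ with Frobenius elements $\sigma$ and $z\sigma$ in $\Gal(F_1/F)$, for suitable primes of $F_1$ above them. Both lie in $\cP$. We have $\mathsf n_w=\mathsf n_{w'}$, and so
\[\nu_{w'}(\mathrm{Frob}_{w'})-\nu_w(\mathrm{Frob}_w)=\gamma(z)\ne0.\]
Suppose that $(\nu_w,\nu_{w'})$ were the restriction of a class $\xi\in H^1(F,\mu_p)$ unramified outside $S_1\cup\{w,w'\}$. Then $\xi$ would be unramified outside $S_1$, so would factor through $\Gal(F_1/F)$. As $z$ is a commutator of elements fixing $\mu_p$, we would have $\xi(z\sigma)=\xi(\sigma)$, a contradiction.

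By local duality and Lemma \ref{lem:PT}, there is therefore a character $\eta$, trivial at $S_1$ and unramified outside $\{w,w'\}$, which pairs non-trivially with $(\nu_w,\nu_{w'})$. It lies in $\cX$, and \eqref{eq:formula} completes the proof.
\end{proof}

\subsection{Prescribing the twisted Selmer group}
Fix an additive character $\theta$ of $\cO/p^{2m}$ which is non-trivial on the minimal non-zero ideal. For a block diagonal alternating matrix $\lambda$ over $\cO$, put
\[\varphi_\lambda(\eta)=\theta\Big(\sum_{i<j}\lambda_{ij}\Xi_{ij}(\eta^+)\Big).\]
For a function $\varphi$ with values of modulus $1$, write $D_{\eta'}\varphi(\eta)=\varphi(\eta+\eta')\overline{\varphi(\eta)}$. Say that $\varphi$ has \emph{low degree} if all its $m(p-1)$-fold differences of this kind are identically $1$.

\begin{lemma}\label{lem:bias}
Suppose that $p^\rho\nmid\lambda$, and let $\varepsilon>0$. There is a finite subspace $\cY_0\subset\cX$ such that $|\mathbb E_{\cY}\,\varphi_\lambda\varphi|\le\varepsilon$ for every finite subspace $\cY\supseteq\cY_0$ and every function $\varphi$ of low degree on $\cY$.
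\end{lemma}

\begin{proof}
Take $s$ and $\Phi=\sum a_\delta[\delta]$ as in Section \ref{ssec:moments}. By \eqref{eq:Phi},
\[\Phi(\eta^+)=\sum_\delta a_\delta\big(\zeta^{\eta^+(\delta)}-1\big),\]
and the terms for $\delta$ and $\delta^*$ are equal. Define $\Psi(\eta)$ to be half of this sum, in the following sense. From each pair $\delta\ne\delta^*$ keep one term. If $p$ is odd, halve the terms with $\delta=\delta^*$. If $p=2$, omit them; they vanish, since $\eta^+(\delta)=2\eta(\delta)=0$.

By Lemma \ref{lem:antisymmetric}, $2\sum_{i<j}\lambda_{ij}\Xi_{ij}(\eta^+)=2\pi^s\Psi(\eta)$ modulo $p^N$. As $N=2m+1$, it follows that $\varphi_\lambda=\theta(\pi^s\Psi)$.

Put $d=2m(p-1)-s-1$. By \eqref{eq:s} we have $d\ge m(p-1)\ge2$. As in \eqref{eq:difference}, and using $\eta_d^+(\delta)=\eta_d(\delta)+\eta_d(\delta^*)$, the $d$-fold difference of $\Psi$ is congruent to $\pi^d\Phi\{\eta_1^+,\dots,\eta_{d-1}^+,\eta_d\}$ modulo $\pi^{d+1}$. Hence, for a non-zero linear form $\tr$ determined by $\theta$,
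\begin{equation}\label{eq:top}
D_{\eta_1}\cdots D_{\eta_d}(\varphi_\lambda\varphi)=\mathbf e\big(\tr\Phi\{\eta_1^+,\dots,\eta_{d-1}^+,\eta_d\}\big),
\end{equation}
where $\mathbf e$ is a fixed non-trivial character of $\F_p$.

Choose in turn large, linearly independent, finite subspaces $\cX_1,\dots,\cX_{d-1}\subset\cX^\circ$, so that condition (ii) of Proposition \ref{prop:nonvanishing} holds for $\chi_i=\eta_i^+$ whenever $\eta_i\in\cX_i$. This is possible because moments are multilinear: once the earlier spaces are fixed, the next is subject to finitely many linear conditions.

When all the $\eta_i$ are non-zero, condition (i) holds too, and the right side of \eqref{eq:top} is a non-trivial character of $\eta_d\in\cX$. Choose a finite subspace $\cX_d$ on which each of these finitely many characters is non-trivial. If $\cY$ contains $\cX_1,\dots,\cX_d$, then $d$ applications of the Cauchy--Schwarz inequality, as in the theory of Gowers norms \cite{Gow01}, give
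\[|\mathbb E_{\cY}\,\varphi_\lambda\varphi|^{2^d}\le\mathbb E_{\eta\in\cY}\,\mathbb E_{\eta_i\in\cX_i}\,D_{\eta_1}\cdots D_{\eta_d}(\varphi_\lambda\varphi)(\eta)\le\sum_{i<d}|\cX_i|^{-1}.\]
The right side can be made as small as we please.
\end{proof}

We also need a statement of Chevalley--Warning type.

\begin{lemma}\label{lem:warning}
Let $P$ be a finite abelian $p$-group and let $d\ge1$. There is $\varepsilon_0>0$ with the following property. If $\cY$ is a finite $\F_p$-vector space, and $f\colon\cY\to P$ has $f(0)=0$ and vanishing $d$-fold differences, then $f$ has at least $\varepsilon_0|\cY|$ zeros.
\end{lemma}

\begin{proof}
Say that a map has degree at most $j$ if its $(j+1)$-fold differences vanish. The indicator function $P\to\F_p$ of $0$ has finite degree, since the augmentation ideal of $\F_p[P]$ is nilpotent. The degree of a composite is at most the product of the degrees \cite[Section 4]{AM21}. So the $\F_p$-valued indicator function of $f^{-1}(0)$ is non-zero, of degree at most some $j=j(P,d)$. The support of a non-zero function of degree at most $j$ has density at least $2^{-j}$. Indeed, a non-constant function has a non-zero difference, whose support is at most twice as large, and we may use induction.
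\end{proof}

\begin{proposition}\label{prop:prescribe}
Let $\Theta$ be a block diagonal alternating form on $U$ with values in $p^{2m-\rho}R/p^{2m}R$. There is a subgroup $\Gamma^\vee\subset\cX$, of order $p$ if $p$ is odd and of order $4$ if $p=2$, all of whose non-zero elements $\eta$ satisfy $\eta=\eta^*$ and
\begin{equation}\label{eq:admissible}
u_i(\eta)\equiv u_i\pmod{p^m},\qquad(u_i(\eta),u_j)\equiv\Theta(u_i,u_j)\pmod{p^{2m}}\qquad\text{for all }i,j.
\end{equation}
\end{proposition}

\begin{proof}
Let $1_\Theta(\eta)$ be $1$ if $\eta^+$ satisfies \eqref{eq:admissible}, and $0$ otherwise. When the first congruence holds, the correction term in \eqref{eq:Xi} vanishes modulo $p^{2m}$. Also $\Xi(\eta^+)$ is alternating modulo $p^{2m}$, by Lemma \ref{lem:antisymmetric}. So the second congruence may be replaced by $\Xi_{ij}(\eta^+)\equiv\Theta(u_i,u_j)$ for $i<j$.

By orthogonality of characters, $1_\Theta$ is an average of the functions
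\[\theta\Big(-\sum_{i<j}\lambda_{ij}\Theta(u_i,u_j)\Big)\,\varphi_\lambda\,\varphi.\]
Here $\lambda$ is taken modulo $p^{2m}$, and $\varphi$ runs over the additive characters evaluated at the tuple $(u_i(\eta^+)-u_i)_i$ modulo $p^m$. By \eqref{eq:difference} each $\varphi$ has low degree, as does its product with any character of $\cX$. The terms with $p^\rho\mid\lambda$ do not depend on $\Theta$. By Lemma \ref{lem:bias}, all Fourier coefficients of $1_\Theta-1_0$ on $\cY$ are therefore as small as we please, once the finite subspace $\cY$ is large enough.

The conditions for $\Theta=0$ hold at $\eta=0$. By \eqref{eq:difference} and Lemma \ref{lem:warning}, applied to $\cY$ and to $\cY^2$, the averages
\[\mathbb E_{\eta\in\cY}\,1_0(\eta)\qquad\text{and}\qquad\mathbb E_{\eta,\eta'\in\cY}\,1_0(\eta)1_0(\eta')1_0(\eta+\eta')\]
have a positive lower bound independent of $\cY$. Replacing one factor $1_0$ by $1_\Theta$ changes such an average by at most the largest Fourier coefficient of $1_\Theta-1_0$. So for large $\cY$ the averages for $1_\Theta$ also have a positive lower bound.

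Taking $\cY\cap\cX^\circ$ large, we may discard those $\eta$ with $\eta^+=0$, and those pairs with $\eta^+$ and $\eta'^+$ dependent. If $p=2$, a remaining pair gives $\Gamma^\vee=\langle\eta^+,\eta'^+\rangle$. If $p$ is odd, take $\Gamma^\vee=\langle\eta^+\rangle$. The conditions for the other non-zero multiples of $\eta^+$ follow by applying automorphisms of $\cO$ over $R$.
\end{proof}

\section{Twisting to produce rational points}\label{sec:points}

We keep the notation of Section \ref{sec:variation}. By linearity, each $a\in U$ has a lift $\tilde a\in H^1(G,(T/p^N)[\Delta])$, which restricts to $a_w\otimes1$ at every $w\in S$. The next result therefore implies Theorem \ref{thm:twist}.

\begin{proposition}\label{prop:forcing}
Let $a\in\Sel(F,T/p^N)$. There is a subgroup $\Gamma^\vee\subset\cX$, fixed pointwise by $*$ and of order $p$ \textup{(}or $4$, if $p=2$\textup{)}, with the following property. For each non-zero $\eta\in\Gamma^\vee$ there is $\xi_\eta\in H^1_f(F,T_\eta)$ having the same image as $\tilde a(\eta)$ in $H^1(G,T_\eta/p^\rho)$.
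\end{proposition}

\begin{proof}
We choose the two blocks of $\Theta$ separately. Consider the $A$-part, and work modulo $p^{2m}$. If $p^\rho\mid a$, take this block to be zero and $\xi_\eta=0$.

Otherwise use Lemma \ref{lem:normal}, in which $t$ is odd. After a change of basis, $a=p^\nu f_1$ with $\nu<\rho$. As $a\in\ker M$, the first row and column of $M$ are divisible by $p^{2m-\rho}$. After a further change of basis, the complementary submatrix is a sum of $2\times2$ alternating blocks. Define $M'$ by replacing the first row and column by zero, and replacing each block divisible by $p^{2m-\rho}$ by $p^{2m-\rho}\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Then $M'\equiv M\pmod{p^{2m-\rho}}$. Over $\cO/p^{2m}$, the kernel of $M'$ is the direct sum of the line spanned by $f_1$ and a module contained in $p^\rho H\otimes\cO$.

Let $U'$ be the submodule obtained by putting $M'$ in place of $M$ in Lemma \ref{lem:normal}. It is its own orthogonal complement. Let $u\mapsto u'$ be the isomorphism matching the two bases, so that $u'\equiv u\pmod{p^{2m-\rho}}$. Set $\Theta(u_i,u_j)=(u_i',u_j)$. This form has matrix $(M'-M)\oplus0$ in the basis of the lemma, so it is alternating and divisible by $p^{2m-\rho}$.

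Do the same for $B$, and take $\Gamma^\vee$ from Proposition \ref{prop:prescribe}. For non-zero $\eta\in\Gamma^\vee$ we have, modulo $p^{2m}$,
\[(u_i(\eta),u_j')=(u_i(\eta),u_j)+(u_i,u_j')+(u_i(\eta)-u_i,u_j'-u_j)=\Theta(u_i,u_j)+\Theta(u_j,u_i)=0.\]
Hence the $A$-part of $U_{2m}(\eta)$ is $U'\otimes\cO$, and $\Sel(F,T_{A,\eta}/p^{2m})=\ker M'$. This group has exactly one cyclic factor of maximal length. By \eqref{eq:structure}, $H^1_f(F,T_{A,\eta})$ is free of rank $1$.

A generator reduces to an element of maximal order in $\ker M'$. After scaling by a unit, it is congruent to $f_1$ modulo $p^\rho$. Let $\xi_\eta$ be $p^\nu$ times this generator. At $\Sigma$, both $\xi_\eta$ and $\tilde a(\eta)$ are congruent to $a$ modulo $p^\rho$. Lemma \ref{lem:good}(i) shows that they agree in $H^1(G,T_\eta/p^\rho)$.
\end{proof}

Now suppose that $A$ and $B$ are the Jacobians of Section \ref{ssec:brauer}. If $\psi$ is trivial at $w$, then local Selmer classes $a_w$ for $T_A(\psi)/p^N$ and $b_w$ for $T_B(\psi^{-1})/p^N$ are points modulo $p^N$, with coefficients in $R$. They have a symbol $\{a_w,b_w\}\in Z(F_w)\otimes R/p^N$. It is independent of the decomposition group chosen, since a change multiplies $a_w$ and $b_w$ by inverse roots of unity.

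\begin{cor}\label{cor:symbol}
Suppose that $A$ and $B$ have finite Shafarevich--Tate groups over all finite extensions of $F$. Let $a\in\Sel(F,T_A(\psi)/p^N)$ and $b\in\Sel(F,T_B(\psi^{-1})/p^N)$. Then there is $z\in Z(F)\otimes\cO$ such that $z\equiv\{a_w,b_w\}\pmod{p^n}$ at every $w\in S$ where $\psi$ is trivial and either $w\ne\tau w$ or $a_w=0$.
\end{cor}

\begin{proof}
Apply Proposition \ref{prop:forcing} to $(a,{}^\tau b)$, and let $\Gamma$ be the quotient of $\Delta$ dual to $\Gamma^\vee$. Put $\iota_\eta=\sum_{\delta\in\Gamma}\zeta^{-\eta(\delta)}[\delta]$. For $\alpha$ in the augmentation ideal of $\cO[\Gamma]$ we have $|\Gamma|\alpha=\sum_{\eta\ne0}\alpha(\eta)\iota_\eta$. Taking $A$-parts, the class
\[\sum_{\eta\ne0}\alpha(\eta)\,\xi_\eta\otimes\iota_\eta\ \in H^1_f\big(F,T_A(\psi)\otimes\cO[\Gamma]\big)\]
is congruent to $|\Gamma|\alpha\tilde a$ modulo $p^\rho$. Now $|\Gamma|$ divides $p^2$, and good modules have no invariants. So this class is $|\Gamma|$ times a class in $H^1_f$ which is congruent to $\alpha\tilde a$ modulo $p^n$. The restriction of the latter class at $w\in S$ is congruent to $a_w\otimes\alpha$.

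Make the same construction for ${}^\tau b$. Then conjugate by $\tau$, which acts on $\Gamma$ by inversion, and apply $[\delta]\mapsto[\delta^{-1}]$. For any $\alpha'$ in the augmentation ideal, this gives a class in $H^1_f(F,T_B(\psi^{-1})\otimes\cO[\Gamma])$ congruent to $b_w\otimes\alpha'$ at all $w\in S$ with $w\ne\tau w$.

As $|\Gamma|\ge3$, we can take $\alpha=1-[\delta]$ and $\alpha'=1-[\delta']$ with $1,\delta,\delta'$ distinct. Their standard inner product is $1$. Let $F'/F$ be the extension cut out by $\psi$ and $\Gamma$, with group $\mathcal G\cong\mu_\ell\times\Gamma$. The idempotents of $\psi$ and $\psi^{-1}$ embed $\cO[\Gamma](\psi^{\pm1})$ in $\cO[\mathcal G]$, and these idempotents have inner product $1/\ell$.

By Section \ref{ssec:selmer}, our two classes come from elements $P\in A(F')\otimes\cO$ and $Q\in B(F')\otimes\cO$. A place $w$ as in the statement splits completely in $F'$. Summing over the places above it shows that $z=\ell\{P,Q\}_{F'/F}$ has the required property.
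\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Throughout this section the hypotheses of Theorem \ref{thm:main} are in force.

\subsection{Products of two curves}
We use the notation of Section \ref{ssec:brauer}, and put $K_\infty=K(A[p^\infty],B[p^\infty])$.

\begin{proposition}\label{prop:two}
Let $S$ be a finite set of places of $K$ containing those dividing $p\infty$ and those of bad reduction for $A$ or $B$. For $v\in S$ let $z_v\in Z(K_v)$, and suppose that $\sum_{v\in S}\langle z_v,\phi\rangle=0$ for all $\phi\in\mathcal B$. Then for every $n\ge1$ there is $z\in Z(K)$ with $z-z_v\in p^nZ(K_v)$ for all $v\in S$.
\end{proposition}

\begin{proof}
By (B) there is a local quadratic extension at which $\Omega(A,\cdot)=-1$, and one at which $\Omega(B,\cdot)=-1$. Keeping one or both, we obtain a collection of local quadratic extensions over which the product of the signs is $-1$ for both $A$ and $B$. Enlarge $S$, with $z_v=0$ at the new places, so that it contains the places below these extensions and the places above $2$.

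Write each $z_v$ as a sum of symbols over finite extensions of $K_v$. Adjoin a symbol $\{0,0\}$ over the base field of each chosen quadratic extension. Adjoin further symbols $\{0,0\}$ over $K_v$, so that the total degree is the same for all $v\in S$. By weak approximation there is a number field $k/K$ with exactly these completions above $S$, and totally ramified at some prime outside $S$. It is linearly disjoint from $K_\infty$.

From now on $S$ denotes the corresponding set of places of $k$. Each $v\in S$ carries one symbol $\{x_v,y_v\}$, with $x_v\in A(k_v)$ and $y_v\in B(k_v)$. Let $S_0\subset S$ be the set of places carrying the chosen quadratic extensions, so that $x_v=y_v=0$ on $S_0$. It suffices to approximate these symbols by an element of $Z(k)$.

Choose a quadratic extension $F_0/k$ which has the chosen completions at $S_0$, is split at the other places of $S$, and ramifies at some prime outside $S$. By the Grunwald--Wang theorem there is a character of $G_{F_0}$ of order $\ell$ which is trivial above $S$, and is trivial at exactly one of some pair of conjugate primes. Let $\psi$ be its quotient by its conjugate. Then $\psi$ cuts out a dihedral extension $F_\psi/k$ of degree $2\ell$. Every non-trivial Galois subextension contains $F_0$, so $F_\psi$ is linearly disjoint from $kK_\infty$. Let $S'$ be the union of $S$ and the primes ramified in $F_\psi$.

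Put $N=2n+4c+5$, and
\[M=\Ind_{F_0}^kT_A(\psi)/p^N,\qquad M'=\Ind_{F_0}^kT_B(\psi^{-1})/p^N.\]
For $v\in S\setminus S_0$ choose one of the two places of $F_0$ above $v$. Under Shapiro's isomorphism, let $a_v$ and $b_v$ be $\partial x_v$ and $\partial y_v$ at that place, and zero at the other. At the remaining places of $S'$ put $a_v=b_v=0$.

An equivariant pairing $M\otimes M'\to\mu_{p^N}$ restricts to a pairing of $T_A/p^N$ with $T_B/p^N$ which is equivariant for $G_{F_\psi}$. By linear disjointness this restriction lies in $\mathcal B$. So \eqref{eq:brauer} gives the orthogonality required in Proposition \ref{prop:classes}. The field $E=F_\psi(A[p^N],B[p^N])$ satisfies the assumption of Section \ref{sec:classes}, with normal subgroup $\Gal(E/F_0(A[p^N],B[p^N]))$ of order $\ell$.

Apply that proposition to $S'$ and $S_0$, with $E_\infty=F_\psi K_\infty$. We obtain $L/k$ and, over $F=LF_0$, classes $a\in\Sel(F,T_A(\psi)/p^N)$ and $b\in\Sel(F,T_B(\psi^{-1})/p^N)$. Above $v\in S\setminus S_0$ there is one place $w$ with $F_w=k_v$ and $\{a_w,b_w\}=\{x_v,y_v\}$. At every other place above $v$, one of $a_w$ and $b_w$ is zero. Above $S_0$ both are zero.

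Parts (a) and (b) of Assumption \ref{ass:twist} hold for $F/L$ by linear disjointness, with the same $c$. The places above $S$ which do not split in $F/L$ are those above $S_0$. As $S_0$ splits completely in $L$, the product in \eqref{eq:parity} is $(-1)^{[L:k]}=-1$ for both $A$ and $B$. Lemma \ref{lem:dihedral} then gives part (c).

Corollary \ref{cor:symbol} now provides an element of $Z(F)\otimes\cO$. Push it forward to $k$, and apply a $\Z_p$-linear retraction $\cO\to\Z_p$. Modulo $p^n$ this is the required cycle.
\end{proof}

\subsection{Products of three or more curves}

\begin{proposition}\label{prop:three}
Let $|I|\ge3$, and let $S$ be a finite set of places of $K$. Then the map $Z_I(K)\to\prod_{v\in S}Z_I(K_v)/p$ is surjective.
\end{proposition}

\begin{proof}
We may assume that $1,2\in I$ and that $S$ is as in Proposition \ref{prop:two}. It suffices to realise one symbol $\{x_i\}_{k'/K_v}$ at one place $v\in S$, and zero at the others. Let $J$ be the product of the $J_i$ with $i\in I\setminus\{1,2\}$.

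We claim that there is a finite extension $K'/K$, linearly disjoint from $K_\infty$, and a point $P=(P_i)\in J(K')$, with the following properties.
\begin{itemize}
\item There are distinct places $w,w'$ above $v$, both with completion $k'$, such that $P$ is close to $(x_i)$ at $w$ and close to $0$ at $w'$.
\item Above each place used to verify (B) for $A$ and $B$, there is a place of local degree $1$.
\end{itemize}
To see this, choose distinct local closed points of $J$, with the prescribed residue fields, in the prescribed open sets. We may take them in one affine open subset of $J$. At each place concerned, choose a morphism from this subset to $\mathbb A^{\dim J}$ which is \'etale at the chosen points and sends them to $0$. Approximate these morphisms by one defined over $K$. By Hilbert's irreducibility theorem, as at the end of Section \ref{sec:classes}, the fibre over a suitable rational point near $0$ is a closed point $P$ as claimed.

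Over $K'$ the varieties $A$ and $B$ still satisfy (A), by Faltings' theorem, and (B). The group $\mathcal B$ is unchanged. Consider the family which is $\{x_1,x_2\}$ at $w$, is $-\{x_1,x_2\}$ at $w'$, and is zero at the other places above $S$. It is orthogonal to $\mathcal B$, so by Proposition \ref{prop:two} it comes from some $z\in Z(K')$ modulo $p$. The push-forward to $K$ of $z\times\prod_iP_i$ is the required cycle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Section \ref{ssec:symbols} we may treat each summand $Z_I$, and each prime $p$, separately. For $|I|\le1$ the result is Conjecture (E) for the curves $C_i$, recalled in the introduction.

Let $|I|\ge2$. By Lemma \ref{lem:divisible}, the $p$-part $\mathcal Z$ of the completed adelic group is a product over a finite set $S$ of places. Let $\mathcal Z_0$ be the subgroup orthogonal to $\mathcal B$ if $|I|=2$, and all of $\mathcal Z$ otherwise. It contains every element orthogonal to $\Br X$.

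We claim that every element of $\mathcal Z_0$ is congruent modulo $p\mathcal Z_0$ to an element of $Z_I(K)$. For $|I|\ge3$ this is Proposition \ref{prop:three}. For $|I|=2$ we have $p^c\mathcal Z\subseteq\mathcal Z_0$, and the claim follows from Proposition \ref{prop:two} with $n=c+1$. Iterating, we write any element of $\mathcal Z_0$ as the image of a series $\sum_{j\ge0}p^jz_j$ with $z_j\in Z_I(K)$. This series converges in the $p$-adic completion of $Z_I(K)$.
\end{proof}

\section{Examples}\label{sec:examples}

It remains to check Assumption \ref{ass:main} in the cases listed in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:node}]
At the given prime, $J_i$ has semistable reduction of toric rank $1$ and trivial component group. The division algebra $\End_K(J_i)\otimes\Q$ acts on the rational character group of the toric part, which is a line. So $\End_K(J_i)=\Z$, and (A) holds.

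By \cite[Proposition 6.3]{Mor23}, at an odd prime of semistable reduction whose component group has odd order, the sign $\Omega$ of the unramified quadratic extension is $(-1)^{\mathfrak f}$, where $\mathfrak f$ is the conductor exponent. Here $\mathfrak f=1$, so (B) holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:elliptic}]
In case (i), both parities occur among the $2^\infty$-Selmer ranks of the quadratic twists of $J_i$, by \cite[Theorem 1.2 and the remark following it]{Mor19}. So $J_i$ has odd $2^\infty$-Selmer rank over some quadratic extension of $K$.

In case (ii) the curves have no complex multiplication, so (A) holds. Let $L$ be a finite extension of $K$ over which $C_i$ has a prime of split multiplicative reduction. Choose a quadratic extension $F/L$ in which this prime is inert, and all other bad primes and all archimedean places split. The root number of $C_i$ over $F$ is $-1$. The $2$-parity conjecture is known for elliptic curves over quadratic extensions of their field of definition \cite{KT82,DD11}, and it gives (B).
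\end{proof}

\end{document}
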